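\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\numberwithin{equation}{section}
\swapnumbers
\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{example}[lemma]{Example}
\newcommand{\bb}[1]{\mathbb{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\newcommand{\mm}{\mathfrak m}
\DeclareMathOperator{\RE}{Re}
\DeclareMathOperator{\IM}{Im}
\newcommand{\step}[1]{\par\medskip\noindent\textit{#1:}}

\begin{document}

{\Large\bf
\begin{flushleft}
Noetherianity of Denjoy--Carleman rings. Division by analytic germs
\end{flushleft}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}}

\begin{abstract}
\noindent
We consider the question whether the local ring of germs in a quasianalytic
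Denjoy--Carleman class is Noetherian. In every dimension $n\geq2$ the answer is in
general negative, even for classes of moderate growth which are arbitrarily close
to the analytic class. For $n=2$ we determine exactly which of these rings are
Noetherian. The classical classes of Denjoy are among them.
\end{abstract}
\begin{flushleft}
{\small{\bf AMS Classification Numbers:} 26E10, 13E05, 46E25, 32B05}
\end{flushleft}

\section{Introduction}

A weight sequence $M$ is a sequence $M_0=1$, $M_k=\mu_1\cdots\mu_k$, which has the
following properties:
\begin{description}
\item[(W1)] $1\leq\mu_1\leq\mu_2\leq\ldots$ and $\mu_k\to\infty$.
\item[(W2)] $\sup_k\mu_k^{1/k}<\infty$.
\end{description}
A smooth function is of class $M$ if locally, with some constants $A$ and $C$,
\[
 |\partial^\alpha f|\leq CA^{|\alpha|}\alpha!\,M_{|\alpha|}
 \qquad\text{for all multi-indices }\alpha\,.
\]
The real-valued germs of class $M$ at $0\in\bb R^n$ form a local ring
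$\mc C_n(M)$. It is closed under differentiation and strictly contains the analytic
germs. Let $\hat f$ denote the Taylor series of $f$ at $0$. The sequence $M$ is
called quasianalytic if $f\mapsto\hat f$ is injective. By the Denjoy--Carleman
theorem, this happens if and only if $\sum_k(k\mu_k)^{-1}=\infty$.

Childress \cite{Ch} showed in 1976 that Weierstrass division fails in the
quasianalytic rings $\mc C_n(M)$, and so does Weierstrass preparation, cf.\
\cite{ABBNZ}. The classical proof of Noetherianity is therefore unavailable.
Whether these rings are Noetherian for $n\geq2$ is a long-standing problem, cf.\
\cite{BM,Th2}.

Several related facts are known. The corresponding rings of formal series are
Noetherian \cite{CC}. Resolution of singularities gives a topological form of
Noetherianity \cite{BM}. It also shows that formal divisibility implies
divisibility, but with a quotient in a possibly larger class \cite{BBB}, and for
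blowing down such a loss of regularity cannot be avoided \cite{BBK}. Closest to
our work is Thilliez \cite{Th1}, who showed that in Gevrey classes, and more
generally in strongly regular ones, the ideal generated by $y^2+x^4$ is not closed.
This rests on flat functions, which do not exist in the quasianalytic case. We know
of no established result which decides Noetherianity for any quasianalytic $M$ and
any $n\geq2$. Unpublished preprints have announced that it always fails; for $n=2$
our results contradict this.

The summation step in Theorem \ref{fail} follows a method of Baranov and Woracek \cite{BW}, developed for
de~Branges spaces. They regard the functions which obey a given majorant as a Banach
space. Then they map $\ell^\infty$ into this space by summing a sequence of kernels
so sparse that, at the $j$-th test point, the $j$-th coefficient can be read off.
We apply this scheme to the functions which are majorized by $M$ and formally
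divisible by a polynomial. The kernels are replaced by entire functions which are
small, but have a large quotient. Whether such functions exist is governed by the
counting function $\nu(r):=\#\{k\geq1:\mu_k\leq r\}$, through the following
condition, in which $0<\theta<1$:
\begin{description}
\item[($\mathbf R_\theta$)] There exists $K>1$ with
 $\displaystyle\liminf_{r\to\infty}\ \frac1{r^\theta}\log\frac{\nu(Kr)}{\nu(r)}>0$.
\end{description}

The paper is arranged as follows. In Section 2 we introduce the Banach space and
collect some facts on polynomial approximation. Section 3 contains the analytic
part of the work. We show that $y^2+x^{2p}$ generates a closed ideal if and only if
$(R_{1-1/p})$ holds, and we prove a division theorem without loss of regularity for
arbitrary plane analytic curves, cf.\ Theorems \ref{fail} and \ref{div}.

In Section 4 we deduce the main result, Theorem \ref{main}: \emph{the ring
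$\mc C_2(M)$ is Noetherian if and only if $M$ is quasianalytic and satisfies
$(R_\theta)$ for every $\theta<1$.} These conditions are necessary in every
dimension $n\geq2$, and both cases occur among quasianalytic sequences, cf.\
Examples \ref{good} and \ref{bad}. We do not prove that the conditions are
sufficient when $n\geq3$.

Throughout, $M$ is a weight sequence, $\mc C_n:=\mc C_n(M)$, and $\mm$ is the
maximal ideal of $\mc C_n$. The letters $c,C,A$ denote positive constants whose
values may change.

\section{The Banach space $R_M(g)$}

We use the following standard facts, cf.\ \cite{BM,Ko,Th2}. Maps of class $M$ are
closed under composition, and the implicit and inverse function theorems hold in
this class. By Taylor's formula with integral remainder, $\mm^k$ consists of the
germs vanishing to order at least $k$, and is generated by the monomials of degree
$k$.

We call a principal ideal $g\,\mc C_2$ \emph{closed} if it contains every
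$f\in\mc C_2$ with $\hat f\in\hat g\,\bb R[[x,y]]$. Such an $f$ lies in
$g\,\mc C_2+\mm^k$ for all $k$. Hence, by Krull's intersection theorem, all
principal ideals are closed if $\mc C_2$ is Noetherian.

For a real polynomial $g$, let $R_M(g)$ be the space of all real
$f\in C^\infty(\bb R^2)$ with $\hat f\in g\,\bb R[[x,y]]$ and
\[
 \|f\|_M:=\sup_{\alpha}\,\sup_{z\in\bb R^2}
 \frac{|\partial^\alpha f(z)|}{\alpha!\,M_{|\alpha|}}<\infty\,.
\]

\begin{proposition}\label{banach}
$\langle R_M(g),\|.\|_M\rangle$ is a Banach space.
\end{proposition}
\begin{proof}
A Cauchy sequence converges uniformly together with all its derivatives, and passing
to the limit in the estimates shows that it converges in norm. By Krull's theorem in
$\bb R[[x,y]]$, a series is divisible by $g$ if it is divisible modulo every power
of the maximal ideal. These are linear conditions, each involving finitely many
Taylor coefficients, so they pass to the limit.
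\end{proof}

\begin{flushleft}\textbf{Negligible sequences and approximation.}\end{flushleft}
\vspace*{-2mm}
Set $\omega(r):=\sup_{k\geq0}\log(r^k/M_k)$. The sequence $M_kr^{-k}$ is
nonincreasing up to $k=\nu(r)$ and increasing afterwards. Thus
\begin{gather}
 e^{-\omega(r)}=\min_kM_kr^{-k}=M_{\nu(r)}r^{-\nu(r)}\,,\label{om1}\\
 \omega(\lambda r)\geq\omega(r)+\nu(r)\log\lambda\,,\qquad
 \omega(r)\leq\nu(r)\log r\,,\qquad \lambda,r\geq1\,.\label{om2}
\end{gather}
In particular $\nu(r)\leq\omega(er)$. Since $\log\log r=o(r^\theta)$, it follows
that \emph{$(R_\theta)$ is equivalent to the same condition with $\omega$ in place
of $\nu$}.

We call a sequence $(\varepsilon_j)$ of nonnegative numbers \emph{negligible} if
$\varepsilon_j\leq Ce^{-\omega(c2^j)}$ for some $c,C>0$ and all large $j$.

\begin{lemma}\label{negl}
Let $(\varepsilon_j)_{j\geq0}$ be negligible. Then the following hold:
\begin{enumerate}[$(i)$]
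\item The sequences $(\varepsilon_{j-1})$, $(2^j\varepsilon_j)$ and
 $(\sum_{i>j}\varepsilon_i)$ are negligible. Moreover,
 $\sum_j2^{jk}\varepsilon_j\leq CA^kM_k$ for all $k\geq0$.
\item If $(R_\theta)$ holds, there exists $b>0$ such that
 $\big(\varepsilon_j^{\,\exp(-b2^{\theta j})}\big)$ is negligible. Moreover,
 $(\varepsilon_j^\beta)$ and $(e^{-\beta\nu(c2^j)})$ are negligible for all
 $\beta,c>0$.
\end{enumerate}
\end{lemma}
\begin{proof}
By (W2) we have $M_{k+1}\leq A^{k+1}M_k$, so \eqref{om1} gives
$re^{-\omega(r)}\leq Ae^{-\omega(r/A)}$. Hence, with new constants,
\[
 \varepsilon_j\leq C2^{-j}e^{-\omega(c2^j)}\leq C2^{-j}M_k(c2^j)^{-k}\,,
\]
and $(i)$ follows.

Under $(R_\theta)$ there are $K>1$ and $\epsilon>0$ with
$\omega(r)\geq\exp(\epsilon(r/K)^\theta)\,\omega(r/K)$ for large $r$. Thus we can
take $b=\epsilon(c/K)^\theta$. The assertion on $(\varepsilon_j^\beta)$ follows,
since $\beta\geq\exp(-b2^{\theta j})$ for large $j$. Finally,
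$\beta\nu(r)\geq\beta\omega(r)/\log r\geq\omega(r/K)$ for large $r$.
\end{proof}

For $\rho,t>0$ set
\[
 \Omega(\rho,t):=\big\{(x,y)\in\bb C^2:\ |\RE x|,|\RE y|<\rho,\ \
 |\IM x|,|\IM y|<t\big\}\,.
\]
The next statement is of a well-known type, cf.\ \cite{Dy,Th3}. We prove the
version which we need.

\begin{lemma}\label{approx}
Let $f$ be a complex-valued germ of class $M$ at $0\in\bb R^2$. Then there exist
$\rho>0$ and polynomials $f_j$, $j\geq0$, such that
$\varepsilon_j:=\sup_{\Omega(\rho,2^{-j})}|f_j|$ is negligible and $f=\sum_jf_j$ on
$(-\rho,\rho)^2$. The series may be differentiated termwise.
\end{lemma}
\begin{proof}
For small $\rho$, the periodic function
$f(2\rho\cos\vartheta_1,2\rho\cos\vartheta_2)$ is of class $M$. Integrating by parts
in its Fourier coefficients, we obtain an expansion in Chebyshev polynomials,
\[
 f=\sum_{m\in\bb N_0^2}c_mT_{m_1}\Big(\frac x{2\rho}\Big)
 T_{m_2}\Big(\frac y{2\rho}\Big),\qquad
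 |c_m|\leq C\Big(\frac{Ak}{|m|}\Big)^kM_k\quad(k\geq0,\ m\neq0),
\]
where $|m|:=\max\{m_1,m_2\}$. Note that $|T_l(z/2\rho)|\leq e^{l|\IM z|/\rho}$ for
$|\RE z|\leq\rho$.

Set $B:=2e^2A$, $r_j:=2^j\rho/(2B)$ and $n_j:=\nu(r_j)$. Let $f_0$ collect the terms
with $|m|\leq Bn_0r_0$. For $j\geq1$, let $f_j$ collect those with
$Bn_{j-1}r_{j-1}<|m|\leq Bn_jr_j$. For such $m$ put $v:=|m|/(Br_j)$ and
$k:=\max\{n_{j-1},\lfloor v\rfloor\}$. Then $n_{j-1}\leq k\leq n_j$ and
$v-1\leq k\leq2v$. Therefore
\[
 |c_m|\leq Ce^{-2k}M_kr_j^{-k}\leq Ce^{-2k}M_{n_{j-1}}r_j^{-n_{j-1}}
 \leq Ce^{2-2v}e^{-\omega(r_{j-1})}\,.
\]
On $\Omega(\rho,2^{-j})$ the product of the two Chebyshev polynomials is bounded by
$e^v$. Summing over $m$ gives $\varepsilon_j\leq C4^je^{-\omega(r_{j-1})}$, which is
negligible. The last assertion follows from Cauchy's estimates and Lemma \ref{negl}.
\end{proof}

\section{Division by analytic germs}

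Let $\varphi\in\bb C\{x,y\}$ be irreducible, and let $d$ be its order at $0$. After a
real linear change of coordinates and multiplication by a unit, $\varphi$ is a
Weierstrass polynomial in $y$ of degree $d$. We then call $\varphi$
\emph{normalized}. By Puiseux's theorem, its zero set $V$ over a small disc
$|x|<\rho_0$ is parametrized by $\gamma(\tau)=(\tau^d,\psi(\tau))$, where $\psi$ is
holomorphic and $\psi(\tau)=O(\tau^d)$. For $x\neq0$ the roots $y(x)$ of
$\varphi(x,\cdot)$ are simple. Decreasing $\rho_0$, we find $L\geq1$ and
$N\in\bb N$ with
\begin{equation}\label{roots}
 |y(x)|\leq L|x|,\quad |y'(x)|\leq L,\quad|\varphi_y(x,y(x))|\geq c|x|^N,
 \qquad0<|x|<\rho_0\,.
\end{equation}
On each of the half-discs $\pm\RE x>0$ the roots form $d$ holomorphic functions,
which we call \emph{half-branches}. For a half-branch, $\IM y(\pm s)$ is a convergent
Puiseux series in $s>0$. If it vanishes identically, we call the half-branch
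\emph{real}. Otherwise $|\IM y(\pm s)|\sim cs^p$ as $s\to0$, and we call the rational
number $p\geq1$ its \emph{exponent}.

This section is devoted to the following two results.

\begin{theorem}\label{fail}
Let $p\geq2$ be an integer, set $g_p:=y^2+x^{2p}$, and assume that $(R_{1-1/p})$
fails. Then there exists a bounded linear map $\Psi:\ell^\infty\to R_M(g_p)$ such
that the germ of $\Psi(\xi)$ does not belong to $g_p\,\mc C_2$ whenever
$\xi\in\ell^\infty\setminus c_0$.
\end{theorem}

\begin{theorem}\label{div}
Assume that $(R_\theta)$ holds. Let $\varphi$ be irreducible and normalized, and
assume that the exponent $p$ of each nonreal half-branch satisfies
$1-1/p\leq\theta$. If $\varphi$ has a real half-branch, assume also that $M$ is
quasianalytic. Then every complex-valued germ $f$ of class $M$ with
$\hat f\in\varphi\,\bb C[[x,y]]$ is of the form $\varphi q$, where $q$ is of class
$M$.
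\end{theorem}

All half-branches of $y\pm ix^p$ have exponent $p$. Dividing by these two factors in
turn and taking real parts, we obtain an exact criterion, in which quasianalyticity
plays no role.

\begin{corollary}\label{exact}
Let $p\geq2$. The ideal $g_p\,\mc C_2$ is closed if and only if $(R_{1-1/p})$
holds. \qed
\end{corollary}

\begin{flushleft}\textbf{a. Sparse sums.}\end{flushleft}
\vspace*{-2mm}
The following functions take the place of the reproducing kernels in \cite{BW}.

\begin{lemma}\label{block}
Assume that $(R_\theta)$ fails for $\theta=1-1/p$. Let $K\geq3$, $N\in\bb N$ and
$\eta\in(0,1)$. Then there exist an entire function $q$ which is real on $\bb R^2$,
a point $w\in(0,\eta)$, and an integer $l\geq N$, such that $f:=g_pq$ satisfies
\[
 \|f\|_M\leq2,\qquad\sup_{\bb R^2}|\partial^\alpha f|\leq\eta\quad(|\alpha|\leq N),
 \qquad|\partial_y^lq(w,0)|\geq\frac12\Big(\frac Ke\Big)^l\,l!\,M_l\,.
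\]
\end{lemma}
\begin{proof}
Set $K':=2^{p+1}K$ and $\epsilon:=\frac14K^{-1/p}$. By assumption there are
arbitrarily large $r$ with
\[
 \Lambda:=\omega(K'r)\leq\exp(\epsilon r^\theta)\,\omega(r)\,.
\]
We take such an $r$, large enough for all estimates below. Put
\[
 k:=\nu(r),\quad s:=\frac1{Kr},\quad w:=s^{1/p},\quad\sigma:=\frac1{K'r},\quad
 \lambda:=\frac\Lambda{\sigma^2}\,,
\]
and define
\[
 u(x):=\exp\big(-\omega(r)-k\cosh(r(x-w))\big),\qquad
 q:=u(x)\int_0^\lambda e^{-vg_p}\,dv\,.
\]
Then $f=u-ue^{-\lambda g_p}$.

For $|\IM\zeta|\leq1$ we have $\RE\cosh\zeta\geq\frac14e^{|\RE\zeta|}$. Hence
$|u|\leq e^{-\omega(r)}$ in the strip $|\IM x|\leq1/r$. Since
$rw/2=2\epsilon r^\theta$ and $k\geq\omega(r)/\log r$, we also have in this strip
\begin{equation}\label{usmall}
 |u(x)|\leq\exp\Big(-\frac k4e^{2\epsilon r^\theta}\Big)\leq e^{-3\Lambda},
 \qquad|\RE x|\leq\frac w2\,.
\end{equation}

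Now let $|\IM x|,|\IM y|\leq\sigma$. If $\RE x^{2p}<0$, then
$|x|\leq\sigma/\sin\frac\pi{4p}$. Since $p\geq2$ and $\sigma$ is small, it follows
that always $\RE x^{2p}\geq-\sigma^2$. Thus $\RE g_p\geq-2\sigma^2$ and
$|e^{-\lambda g_p}|\leq e^{2\Lambda}$. If in addition $|\RE x|\geq w/2$, then,
because $\sigma/w$ is small,
\[
 \RE x^{2p}\geq\tfrac12(w/2)^{2p}=2\sigma^2\,,
\]
and hence $|e^{-\lambda g_p}|\leq e^{-\Lambda}$. Together with \eqref{usmall} this
shows that $|ue^{-\lambda g_p}|\leq e^{-\Lambda}$ on the whole tube. Cauchy's
estimates and \eqref{om1} give, on $\bb R^2$,
\[
 \frac{|\partial^\alpha f|}{\alpha!}\leq
 r^{|\alpha|}e^{-\omega(r)}+(K'r)^{|\alpha|}e^{-\omega(K'r)}
 \leq2\min\Big\{M_{|\alpha|},\frac{M_{|\alpha|+1}}r\Big\}\,.
\]
This proves the first two assertions.

Put $m:=\lfloor k/2\rfloor$ and $l:=2m$. Since $g_p(w,y)=y^2+s^2$, we have
\[
 \frac{|\partial_y^lq(w,0)|}{l!}=\frac{u(w)}{s^{l+2}}\int_0^{\lambda s^2}
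 \frac{v^me^{-v}}{m!}\,dv\,.
\]
The integrand is a probability density on $(0,\infty)$ with mean $m+1$. By
\eqref{om2} we have $\lambda s^2=4^{p+1}\Lambda\geq4^{p+1}k\geq2(m+1)$, so the
integral is at least $\frac12$. Moreover, $u(w)=e^{-k}M_kr^{-k}$, $s<1$ and
$l\leq k\leq l+2$. Hence the right side is at least
$\frac12(K/e)^kM_k\geq\frac12(K/e)^lM_l$. Finally, $w\to0$ and $l\to\infty$ as
$r\to\infty$.
\end{proof}

\begin{proof}[Proof (of Theorem \ref{fail})]\mbox{}
\step{Step 1, Choice of a sparse sequence}
We choose inductively entire functions $q_j$, points $w_j\in(0,1/j)$ and integers
$l_j\geq j+2$, $j\geq1$. With $f_j:=g_pq_j$ and
\[
 \mc L_j(f):=\frac{\partial_y^{l_j}(f/g_p)(w_j,0)}{l_j!\,M_{l_j}}\,,
\]
they are to satisfy
\begin{enumerate}[$(i)$]
\item $\|f_j\|_M\leq2^{-j}$ and $|\mc L_j(f_j)|\geq j^{l_j}$;
\item $|\mc L_j(f_i)|\leq2^{-j}$ for $i<j$;
\item $|\mc L_i(f_j)|\leq2^{-j}$ for $i<j$.
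\end{enumerate}
At the $j$-th step apply Lemma \ref{block} with $K=4ej$, and multiply the resulting
function by $2^{-j-1}$. This gives $(i)$. Each earlier $q_i$ is entire, so
$|\partial_y^lq_i(w,0)|\leq C_i\,l!$ for $0<w<1$. Since $M_l\to\infty$, condition
$(ii)$ holds if $N$ is large. Each earlier $\mc L_i$ is a linear combination of
finitely many derivatives at one point. Hence $(iii)$ holds if $N$ is large and
$\eta$ is small.

\step{Step 2, The map $\Psi$}
By $(i)$ and Proposition \ref{banach}, $\Psi(\xi):=\sum_j\xi_jf_j$ defines a
contraction of $\ell^\infty$ into $R_M(g_p)$. The functionals $\mc L_j$ are
continuous on this space, and $\sum_{i\neq j}|\mc L_j(f_i)|\leq j2^{-j}\leq1$.
Therefore
\[
 |\mc L_j(\Psi(\xi))|\geq|\xi_j|\,j^{l_j}-\|\xi\|_\infty\,.
\]
If $\Psi(\xi)=g_pq$ near $0$ with $q\in\mc C_2$, the left side is at most
$CA^{l_j}$ for large $j$. This forces $\xi_j\to0$.
\end{proof}

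\begin{flushleft}\textbf{b. Propagation along a branch.}\end{flushleft}
\vspace*{-2mm}
We will use the two-constants theorem in the following form, where $D(s,\delta)$
denotes an open disc. There is an absolute constant $\beta\in(0,1)$ such that, for
$G$ holomorphic with $|G|\leq1$ in $D(s,4\delta)$, and for $0<\varepsilon\leq1$,
\begin{equation}\label{two}
 |G|\leq\varepsilon\ \text{ on }[s-\delta,s]\quad\Longrightarrow\quad
 |G|\leq\varepsilon^\beta\ \text{ on }D(s,2\delta)\,.
\end{equation}

\begin{proof}[Proof (of Theorem \ref{div})]
Take $\rho$, $f_j$, $\varepsilon_j$ from Lemma \ref{approx}. Multiplying $f$ by a
constant, we may assume that $\sum_j\varepsilon_j\leq1$. Set $t_j:=2^{-j}$ and
$F_j:=f_0+\ldots+f_j$, so that $|F_j|\leq1$ on $\Omega(\rho,t_j)$. We only consider
$j\geq j_0$, where $j_0$ is large and does not depend on the points chosen below.

\step{Step 1, $F_j$ is small on $V$ near the origin}
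We claim that
\[
 \varepsilon_j':=\sup\big\{|F_j(x,y)|:\,(x,y)\in V,\ |x|\leq t_j/(2L)\big\}
\]
is negligible. By \eqref{roots}, $\gamma$ maps the disc
$|\tau|<\varrho_j:=(t_j/L)^{1/d}$ into $\Omega(\rho,t_j)$. Let $b_l$ be the Taylor
coefficients of $F_j\circ\gamma$. Then $|b_l|\varrho_j^l\leq1$. Since
$\hat f\circ\gamma=0$, the number $-b_l$ is the sum of the $l$-th coefficients of
the functions $f_i\circ\gamma$, $i>j$. Thus
\[
 |b_l|\varrho_j^l\leq\sum_{i>j}\varepsilon_i2^{(i-j)l/d}\,.
\]
Let $\varepsilon_i\leq Ce^{-\omega(c2^i)}$, and set $k:=\nu(c2^j)$. By \eqref{om2},
$\varepsilon_i\leq Ce^{-\omega(c2^j)}2^{-(i-j)k}$ for $i>j$. Hence
$|b_l|\varrho_j^l\leq Ce^{-\omega(c2^j)}$ for $l<k$. Summing the Taylor series for
$|\tau|\leq2^{-1/d}\varrho_j$, we obtain
\[
 \varepsilon_j'\leq C\big(e^{-\omega(c2^j)}+2^{-k/d}\big)\,.
\]
This is negligible by Lemma \ref{negl}, $(ii)$.

\step{Step 2, $F_j$ is small on $V$ near the real plane}
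Along a real half-branch, the function $s\mapsto f(\pm s^d,y(\pm s^d))$ is the
composition of $f$ with a curve in $\bb R^2$ which is analytic at $s=0$. It is
therefore of class $M$, and its Taylor series is zero. By quasianalyticity it
vanishes near $0$. Hence we can fix $\rho'>0$ with $2L\rho'<\min\{\rho,\rho_0\}$
such that, for $0<s\leq\rho'$:
\begin{itemize}
\item[--] on each real half-branch, $f(\pm s,y(\pm s))=0$;
\item[--] on each nonreal half-branch, $|\IM y(\pm s)|$ is increasing and at least
 $cs^p$.
\end{itemize}
We claim that, for sufficiently small $\kappa\in(0,\frac1{16L})$, the sequence
\[
 \varepsilon_j'':=\sup\big\{|F_j(z)|:\,z\in V\cap\Omega(\rho',\kappa t_j)\big\}
\]
is negligible.

Set $\delta:=t_j/(16L)$, and let $(x_0,y_0)\in V\cap\Omega(\rho',\kappa t_j)$. If
$|x_0|\leq8\delta$, then Step 1 applies. Otherwise $a:=|\RE x_0|>7\delta$, because
$|\IM x_0|<\delta$. By symmetry we may assume that $\RE x_0>0$. Let $y(x)$ be the
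half-branch with $y(x_0)=y_0$. By \eqref{roots} and monotonicity,
\begin{equation}\label{imag}
 |\IM y(s)|\leq|\IM y(a)|\leq2L\kappa t_j\leq t_j/8,\qquad0<s\leq a\,.
\end{equation}
For $4\delta\leq s\leq a$ and $x\in D(s,4\delta)$ it follows that
$|\IM y(x)|\leq3t_j/8$, and that $(x,y(x))\in\Omega(\rho,t_j)$. Thus
$G(x):=F_j(x,y(x))$ is holomorphic and bounded by $1$ on each of these discs.

If the half-branch is real, then $|G|\leq\sum_{i>j}\varepsilon_i$ on
$[a-\delta,a]$. By \eqref{two} we get
$|G(x_0)|\leq(\sum_{i>j}\varepsilon_i)^\beta$, and this bound is negligible.

If it has exponent $p$, then \eqref{imag} gives $a\leq C(\kappa t_j)^{1/p}$. Hence
\[
 a/\delta\leq C\kappa^{1/p}\,2^{j(1-1/p)}\leq C\kappa^{1/p}\,2^{\theta j}\,,
\]
where $C$ does not depend on $\kappa$. We have $|G|\leq\varepsilon_j'$ on
$[3\delta,4\delta]$. Apply \eqref{two} successively with
$s=4\delta,5\delta,\ldots,\lfloor a/\delta\rfloor\delta$. The last disc
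$D(s,2\delta)$ contains $x_0$, and therefore
\[
 |G(x_0)|\leq(\varepsilon_j')^{\beta^{a/\delta}},\qquad
 \beta^{a/\delta}\geq\exp\big(-C\kappa^{1/p}\,2^{\theta j}\big)\,.
\]
The sequence $(\varepsilon_j')$ does not depend on $\kappa$. By Lemma \ref{negl},
$(ii)$, this bound is negligible once $\kappa$ is small. There are only finitely many
half-branches, so the claim follows.

\step{Step 3, Estimate of the quotient}
Fix $a=(a_1,a_2)\in\bb R^2$ with $|a_1|,|a_2|<\rho'/2$ and $\varphi(a)\neq0$. All
bounds in this step are independent of $a$. Set $\ell_j:=\kappa t_j/4$ and
$h_j:=\ell_j/(8dL)$. Let $B_j$ be the closed bidisc with centre $a$ and radius $h_j$.

Choose a circle $\Gamma_j$ with centre $a_2$ and radius in $[\ell_j,2\ell_j]$ whose
distance from the $d$ roots of $\varphi(a_1,\cdot)$ is at least $\ell_j/(4d)$. By
\eqref{roots}, each root of $\varphi(x,\cdot)$ lies within $L|x-a_1|$ of a root of
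$\varphi(a_1,\cdot)$. Hence $|\varphi(x,\eta)|\geq(\ell_j/8d)^d$ for
$|x-a_1|\leq h_j$ and $\eta\in\Gamma_j$. So we may define holomorphic functions
\[
 Q_j(x,y):=\frac1{2\pi i}\int_{\Gamma_j}
 \frac{F_j(x,\eta)}{\varphi(x,\eta)(\eta-y)}\,d\eta,\qquad(x,y)\in B_j\,.
\]
The function $Q_{j_0}$ is bounded by a constant. For $j>j_0$ and $(x,y)\in B_j$ with
$x\neq0$, the residue theorem gives
\[
 (Q_j-Q_{j-1})(x,y)=\frac1{2\pi i}\int_{\Gamma_j}
 \frac{f_j(x,\eta)\,d\eta}{\varphi(x,\eta)(\eta-y)}
 -\sum_\eta\frac{F_{j-1}(x,\eta)}{\varphi_y(x,\eta)(\eta-y)}\,.
\]
The sum runs over the roots of $\varphi(x,\cdot)$ between $\Gamma_j$ and
$\Gamma_{j-1}$. For these roots, $(x,\eta)\in V\cap\Omega(\rho',\kappa t_{j-1})$. In
both terms $|\eta-y|\geq\ell_j/2$. Using \eqref{roots}, we obtain
\[
 |x^N(Q_j-Q_{j-1})|\leq C2^{jd}(\varepsilon_j+\varepsilon_{j-1}'')
 \qquad\text{on }B_j\,.
\]
One of the circles $|x-a_1|=h_j$ and $|x-a_1|=h_j/2$ has distance at least $h_j/4$
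from $0$. By the maximum principle, on the bidisc with centre $a$ and radius $h_j/2$,
\[
 |Q_j-Q_{j-1}|\leq C2^{j(d+N)}(\varepsilon_j+\varepsilon_{j-1}'')\,.
\]
The right side is negligible. Cauchy's estimates and Lemma \ref{negl}, $(i)$, now
yield
\[
 |\partial^\alpha Q_j(a)|\leq CA^{|\alpha|}\alpha!\,M_{|\alpha|},\qquad j\geq j_0\,.
\]
Since $\varphi(a)\neq0$, for large $j$ no root lies inside $\Gamma_j$, and then
$Q_j=F_j/\varphi$ near $a$. Letting $j\to\infty$, we conclude that
\begin{equation}\label{quot}
 |\partial^\alpha(f/\varphi)(a)|\leq CA^{|\alpha|}\alpha!\,M_{|\alpha|}\,.
\end{equation}

\step{Step 4, Smoothness of the quotient}
A real zero of $\varphi$ near $0$, other than $0$ itself, lies on a real half-branch.
Near such a point $\varphi$ is a unit times $y-y(x)$, and $f$ vanishes on the curve
$y=y(x)$. Hence $q:=f/\varphi$ extends smoothly to a punctured neighbourhood of $0$,
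where \eqref{quot} holds by continuity. All derivatives of $q$ are bounded, and hence
Lipschitz, on a punctured disc. Thus $q$ extends smoothly to $0$ and is of class $M$.
\end{proof}

\section{The ring $\mc C_2(M)$}

We come to the main result.

\begin{theorem}\label{main}
Let $M$ be a weight sequence. Then the following are equivalent:
\begin{enumerate}[$(i)$]
\item The ring $\mc C_2(M)$ is Noetherian.
\item $M$ is quasianalytic, and $y^2+x^{2p}$ generates a closed ideal for each
 $p\geq2$.
\item $M$ is quasianalytic, and $(R_\theta)$ holds for each $\theta\in(0,1)$.
\end{enumerate}
If these conditions fail, then $\mc C_n(M)$ is not Noetherian for any $n\geq2$.
\end{theorem}

The passage from analytic germs to germs of class $M$ requires two lemmata. They
adapt classical arguments of Tougeron \cite{To}, and we claim no novelty for them.

Let $\hat\mm$ be the maximal ideal of the factorial ring $\bb R[[x,y]]$. Two series
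are coprime if and only if the ideal they generate contains some $\hat\mm^N$. By
Nakayama's lemma, such an inclusion persists when the series are changed by elements
of $\hat\mm^{N+1}$. Also by Nakayama's lemma, for $f_1,f_2\in\mc C_2$,
\begin{equation}\label{nak}
 \hat\mm^N\subseteq(\hat f_1,\hat f_2)\quad\Longrightarrow\quad
 \mm^N\subseteq(f_1,f_2)\,.
\end{equation}

\begin{lemma}\label{factor}
Let $f\in\mc C_2$ with $\hat f\neq0$, and let $\pi$ be an irreducible factor of
$\hat f$. Then there exists $g\in\mc C_2$ such that $\hat g$ is a unit times $\pi$.
\end{lemma}
\begin{proof}
One of the partial derivatives of $\pi$ has lower order than $\pi$, and is therefore
not divisible by $\pi$. The corresponding differentiation lowers the multiplicity of
$\pi$ in $\hat f$ by exactly one. Thus we may assume that $\hat f=\pi\chi$, where
$\pi$ does not divide $\chi$.

Choose $N\geq1$ with $\hat\mm^N\subseteq(\pi,\chi)$. Let $P$ and $Q$ be the Taylor
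polynomials of $\pi$ and $\chi$ of degree $3N$. By \eqref{nak}, we have
$f-PQ\in\mm^{3N+1}\subseteq\mm^{N+1}(P,Q)^2$. Hence
\[
 f=aP^2+(1+b)PQ+cQ^2,\qquad a,b,c\in\mm^{N+1}\,.
\]
The germ $\lambda:=\frac12\big(1+b+\sqrt{(1+b)^2-4ac}\,\big)$ is a unit of $\mc C_2$
and satisfies $\lambda+ac/\lambda=1+b$. Therefore
\[
 f=\lambda gh,\qquad g:=P+\frac c\lambda Q,\quad h:=Q+\frac a\lambda P\,.
\]
Modulo $\hat\mm^{N+1}$ we have $\hat g\equiv\pi$ and $\hat h\equiv\chi$. So $\pi$ is
coprime to $\hat h$, and $\hat g$ is coprime to $\chi$. From
$\pi\chi=\hat\lambda\hat g\hat h$ it follows that $\pi$ and $\hat g$ divide each
other.
\end{proof}

\begin{lemma}\label{poly}
Let $g\in\mc C_2$, and assume that $\hat g$ is irreducible. Then there exists a germ
of a diffeomorphism $\Phi$ of class $M$, with $\Phi(0)=0$, such that $g\circ\Phi$ is
a polynomial.
\end{lemma}
\begin{proof}
Suppose that an irreducible series $\pi$ divides both $\hat g_x$ and $\hat g_y$. Let
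$\gamma$ be a formal parametrization of a complex branch of $\pi$. Then
$(\hat g\circ\gamma)'=0$, so $\hat g\circ\gamma=0$, and $\pi$ divides $\hat g$. Hence
$\hat g$ divides both of its partial derivatives, which is impossible. Thus
$\hat g_x$ and $\hat g_y$ are coprime, and \eqref{nak} gives
$\mm^N\subseteq(g_x,g_y)$ for some $N$.

Let $P$ be the Taylor polynomial of $g$ of degree $2N+1$. Then
$P-g=\nabla g^TE\,\nabla g$, where $E$ is a $2\times2$ matrix with entries in
$\mm^2$. By Taylor's formula,
\[
 g(z+v)=g(z)+\nabla g(z)^Tv+v^TH(z,v)\,v
\]
with a matrix $H$ of class $M$. By the implicit function theorem, the equation
\[
 Y+Y^TH\big(z,Y\nabla g(z)\big)\,Y=E(z)
\]
has a matrix solution $Y(z)$ of class $M$ with $Y(0)=0$. The equation also shows that
$Y(z)=O(|z|^2)$. Hence $\Phi(z):=z+Y(z)\nabla g(z)$ is a diffeomorphism near $0$, and
$g\circ\Phi=P$.
\end{proof}

\begin{proof}[Proof (of Theorem \ref{main})]
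If $\mc C_2$ is Noetherian, then Krull's theorem shows that $\bigcap_k\mm^k=\{0\}$
and that principal ideals are closed. This is $(i)\Rightarrow(ii)$. The equivalence
$(ii)\Leftrightarrow(iii)$ follows from Corollary \ref{exact}, since $(R_\theta)$
becomes stronger as $\theta$ increases. Restriction to a coordinate plane maps
$\mc C_n$ onto $\mc C_2$, so the last assertion will follow from the equivalences.

\step{$(iii)\Rightarrow(i)$}
Let $P$ be a real polynomial, $P\neq0$, and factor it into irreducibles in
$\bb C\{x,y\}$. After normalization, Theorem \ref{div} applies to each factor, with
$\theta$ close to $1$. Dividing by one factor after another and taking real parts, we
see that $P\,\mc C_2$ is closed. By Lemma \ref{poly}, it follows that $g\,\mc C_2$ is
closed whenever $\hat g$ is irreducible.

Let $\mathfrak p\neq\{0\}$ be a prime ideal of $\mc C_2$. By quasianalyticity, every
nonzero germ has finite order. Choose $f\in\mathfrak p\setminus\{0\}$ of least order,
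and let $\pi$ be an irreducible factor of $\hat f$. Take $g$ from Lemma \ref{factor}.
Since $g\,\mc C_2$ is closed, we have $f=gf_1$ with $f_1\in\mc C_2$. The order of
$f_1$ is less than that of $f$. Hence $f_1\notin\mathfrak p$, and so
$g\in\mathfrak p$.

If $\pi$ divides $\hat h$ for all $h\in\mathfrak p$, then $\mathfrak p=g\,\mc C_2$,
again by closedness. Otherwise some $h\in\mathfrak p$ has $\hat h$ coprime to
$\hat g$. Then $\mathfrak p$ contains a power of $\mm$ by \eqref{nak}, and hence
$\mathfrak p=\mm=(x,y)$.

Thus every prime ideal is finitely generated. By Cohen's theorem
\cite[Theorem 3.4]{Ma}, the ring $\mc C_2$ is Noetherian.
\end{proof}

Both alternatives occur for quasianalytic sequences.

\begin{example}\label{good}
For large $k$, let $\mu_k=(\log k)^s$ with $0<s\leq1$, or let
$\mu_k=\log k\cdot\log\log k\cdots$ with finitely many iterated logarithms. These
sequences are quasianalytic and include those which define the classes of Denjoy.
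We have, respectively,
\[
 \log\nu(r)\sim r^{1/s}\qquad\text{and}\qquad
 \log\nu(r)\sim\frac r{\log r\cdot\log\log r\cdots}\,.
\]
Hence $(R_\theta)$ holds with $K=2$ for all $\theta<1$, and $\mc C_2(M)$ is
Noetherian. Its completion is $\bb R[[x,y]]$. So it is a regular local ring, and in
particular factorial, although Weierstrass division fails in it.
\end{example}

\begin{example}\label{bad}
Let $M'$ be any weight sequence. Choose integers $k_2<k_3<\ldots$ such that
\[
 k_{j+1}\geq jk_j\,e^{j!+1}\qquad\text{and}\qquad M'_k\geq(j!)^k\ \text{ for }
 k\geq k_j\,.
\]
Set $\mu_k:=1$ for $k\leq k_2$, and
\[
 \mu_k:=\begin{cases}(j-1)!\,k/k_j\,,&k_j\leq k\leq jk_j\,,\\
 j!\,,&jk_j\leq k\leq k_{j+1}\,.\end{cases}
\]
Then $\mu_k$ is nondecreasing and $\mu_k/k$ is nonincreasing. Hence $M$ is a weight
sequence, and it has moderate growth: $\mu_{2k}\leq2\mu_k$. Each range
$jk_j<k\leq k_{j+1}$ contributes at least $1$ to $\sum_k(k\mu_k)^{-1}$, so $M$ is
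quasianalytic. Moreover, $M_k\leq\mu_k^k\leq M'_k$ for all $k$.

For $r=(j-1)!$ and $1<K<j$ we have $\nu(r)=k_j$ and $\nu(Kr)\leq Kk_j$. Thus
$(R_\theta)$ fails for every $\theta$. We conclude that \emph{every non-analytic
Denjoy--Carleman class contains a quasianalytic class of moderate growth whose local
rings are not Noetherian in any dimension $n\geq2$}. For this class, already the
ideal generated by $y^2+x^4$ is not closed.
\end{example}

\begin{remark}
Dimension two enters the proof of $(iii)\Rightarrow(i)$ through the Puiseux
parametrization and through the fact that reduced plane curves have isolated
singularities. It remains open whether $(iii)$ implies that $\mc C_n(M)$ is
Noetherian for $n\geq3$.
\end{remark}

\end{document}
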